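\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\zero}{\hat 0}
\newcommand{\one}{\hat 1}

\begin{document}

\title{Unavoidable faces of polyhedral spheres and Gorenstein* lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Perles and Kalai conjectured that every convex polytope of large dimension has a
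$k$-face from a finite list which depends only on $k$. We prove that this holds
with no convexity assumption. For $k\geq 3$ and $d\geq k(k+1)/2-1$, every strongly
regular cell decomposition of $S^{d-1}$, and more generally every lattice of rank
$d+1$ which is Gorenstein* over $\bbF_2$, has a $k$-face from a finite list. For
$k=3$ the bound on $d$ is the best possible. The main tool is an inequality of
Gr\"unbaum--Kalai--Sarkaria type for cells which need not be simplices.
\end{abstract}

\maketitle

\section{Introduction}

A convex polytope $P$ of large dimension $d$ may be very complicated, but some of
its faces of a given low dimension tend to be small. The following instances are
classical.
\begin{enumerate}
\item If $d\geq 3$, then $P$ has a $2$-face with at most $5$ vertices (Euler's
formula). If $d\geq 5$, it has one with at most $4$ vertices (Kalai [K1]).
\item If $P$ is simple and $d\geq 2k-1$, then $P$ has a $k$-face whose number of
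vertices is bounded in terms of $k$ (Nikulin [N]).
\item If $P$ is rational and $d\geq 9$, then $P$ has a $3$-face from a finite list
(Meisinger, Kleinschmidt and Kalai [MKK]).
\end{enumerate}

A conjecture which goes back to Perles and Kalai (see [K1], [MKK]) says that for
each $k$ there is such a finite list of $k$-faces for all polytopes of sufficiently
large dimension. Kalai's stronger cube--simplex conjecture says that the simplex
and the cube suffice. Recently De Loera, Fang, Guo, Lu and Zheng [DFGLZ] proved the
latter for simple polytopes. They also showed that every polytope of dimension at
least $15$ has a $3$-face with at most $13$ facets.

The results of [MKK] and [DFGLZ] on $3$-faces come from linear programming with
inequalities for flag numbers, among them the nonnegativity of the toric
$g$-vector. For polytopes this nonnegativity follows from the Hard Lefschetz
theorem, and Karu's proof of that theorem [Ka] removes the rationality assumption
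in (3). The question of unavoidable faces, however, makes sense for any polyhedral
sphere, for instance for a nonprojective complete fan or for an oriented matroid.
In that generality the nonnegativity of the toric $g$-vector is a conjecture of
Stanley [S], and we know of no earlier finite list even for $k=3$.

In this paper we settle the question for all polyhedral spheres and all $k$. We
work with lattices which are Gorenstein* over $\bbF_2$ (Definition
\ref{def:gor}). As for face lattices of polytopes, a lattice of rank $d+1$ is said
to have {\em dimension} $d$, its elements of rank $k+1$ are its {\em $k$-faces},
and its maximal totally ordered subsets are its {\em flags}. Put
$$d(2)=3,\qquad d(k)=\frac{k(k+1)}{2}-1\quad\text{for }k\geq 3.$$
Our main result is the following bounded face theorem.

\begin{thm}[BF]\label{thm:BF}
For every $k\geq 2$ there is a number $M=M(k)$ with the following property. Every
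Gorenstein* lattice $L$ of dimension at least $d(k)$ has a $k$-face with at most
$M$ flags. Moreover, the proportion of the flags of $L$ which pass through such a
face is at least $1/M$.
\end{thm}

A $k$-face with at most $M$ flags has at most $(k+2)M$ faces, so it belongs to one
of finitely many combinatorial types. The conjecture of Perles and Kalai is the
special case of a polytopal lattice. One cannot replace $d(k)$ by a number less
than $2k-1$, so the theorem is sharp for $k=2,3$. Nor can one drop the assumption
that $L$ is a lattice (Remark \ref{rem:sharp}). We do not know the optimal
dimension for $k\geq 4$. Our $M(k)$ is a tower of exponentials, and we do not prove
the cube--simplex conjecture.

We deduce the (BF) theorem from a statement about flag numbers. Let $\Phi(L)$ be
the number of flags of $L$. For a sequence $\alpha=(a_1,\dots,a_s)$ of positive
integers with sum $\rk L$, let $f_\alpha(L)$ be the number of partial flags
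$\zero=y_0<y_1<\dots<y_s=\one$ with $\rk y_i-\rk y_{i-1}=a_i$.

\begin{thm}[FN]\label{thm:FN}
For every $r\geq 1$ there is a number $K(r)$ such that every Gorenstein* lattice
$L$ of rank $r$ satisfies
$$\Phi(L)\leq K(r)\,f_\lambda(L)$$
for some strictly decreasing sequence $\lambda$.
\end{thm}

Such a $\lambda$ has fewer than $\sqrt{2r}$ terms. For polytopes B\'ar\'any asked
whether the number of flags is at most a constant times the number of faces, that
is, whether two terms suffice. This is known in dimension at most $4$. Bondarenko
and Poliakova [BP] bound the number of flags by a fixed power of the number of
faces, the power being $4/3$ in dimension $5$. We shall need, and prove, the linear
bound for all Gorenstein* lattices of dimension $5$.

The topological content of both theorems is the following inequality.

\begin{thm}\label{thm:shadow}
Let $L$ be a Gorenstein* lattice of rank $r$ and let $r/2\leq a<r$. Let $\cF$ be a
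set of faces of rank $a$, each with at most $m$ flags, and let $\cF^-$ be the set
of faces of rank $a-1$ which lie in a member of $\cF$. Then
$$|\cF|\leq 2^{10a^2m}\,|\cF^-|.$$
\end{thm}

For simplicial complexes which are PL embedded in a sphere this is, up to the
constant, the Gr\"unbaum--Kalai--Sarkaria inequality. Adiprasito [A] derives it
from a Lefschetz theorem for generic coordinates of the vertices. A cell which is
not a simplex is not flat in generic coordinates, and a general lattice has no flat
realization at all, so we argue differently. By induction on links of vertices we
show that a family which violates the inequality carries a complete homological
minor in the sense of Wagner [W], who proposed this approach in the simplicial
case. The van Kampen--Flores obstruction then gives a contradiction. The dependence
of the constant on $m$ does no harm: we apply the inequality only to partial flags
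which are about as numerous as full flags, and most of these cut $L$ into intervals
of bounded size.

The paper is arranged as follows. Section 2 fixes the terminology and records two
acyclicity lemmas. In section 3 we review homological minors and prove the van
Kampen--Flores theorem for Gorenstein* lattices. Section 4 contains a sampling
lemma from linear algebra, which is used in section 5 to construct minors. Theorem
\ref{thm:shadow} and its dual follow in section 6. In section 7 we prove the (FN)
and (BF) theorems. Section 8 treats flags in dimension $5$. It depends only on
section 2, and its result is used in section 7 to lower the dimension bound by one.

\section{Preliminaries on lattices and spheres}

All posets are finite. All vector spaces and homology groups are over
$\bbF=\bbF_2$, and $\bbF^X$ denotes the vector space with basis $X$. An element of
$X$ {\em occurs} in a vector if its coefficient is nonzero.

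Let $L$ be a graded lattice with least element $\zero$, greatest element $\one$ and
rank function $\rk$. We call its elements {\em faces} and denote by $L_j$ the set of
faces of rank $j$. The faces of rank $1$ and $2$ are the {\em vertices} and the
{\em edges}. Let $V(x)$ be the set of vertices $v\leq x$. Let $\Phi(x,y)$ be the
number of flags of the interval $[x,y]$, and put $\Phi(x)=\Phi(\zero,x)$. Then
$$V(x\wedge y)=V(x)\cap V(y),\qquad |V(x)|\leq\Phi(x),$$
and $\Phi(x',y')\leq\Phi(x,y)$ whenever $[x',y']\subset[x,y]$. In particular
$x\wedge y=\zero$ if and only if $x$ and $y$ have no common vertex.

The lattice $L$ is {\em thin} if every interval of rank $2$ has exactly two middle
elements. In this case we have the {\em cellular complex} $C(L)$, where
$C_j(L)=\bbF^{L_j}$ and $\partial x$ is the sum of the faces covered by $x$. Note
that it is graded by rank and includes both $\zero$ and $\one$.

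\begin{defn}\label{def:gor}
A graded lattice $L$ is {\em Gorenstein*} if for all $x<y$ the order complex of the
open interval $(x,y)$ has the reduced homology of a sphere of dimension
$\rk y-\rk x-2$.
\end{defn}

Such a lattice is thin. Its intervals and its order dual are again Gorenstein*.

\begin{example}
A regular CW complex is {\em strongly regular} if the intersection of two closed
cells is a closed cell or is empty. The cells of a strongly regular decomposition
of $S^{d-1}$, together with $\zero$ and $\one$, form a Gorenstein* lattice of
dimension $d$. Indeed, the order complexes in the definition are links in the
barycentric subdivision, which triangulates a sphere. No PL assumption is needed.
This includes the face lattices of convex $d$-polytopes, of complete fans of pointed
cones in $\bbR^d$, and of oriented matroids. It also includes the lattice of faces
of a closed $d$-cell in any strongly regular complex. So the (BF) theorem gives a
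bounded $k$-cell in every such complex of dimension at least $d(k)$.
\end{example}

The next two lemmas are standard (compare [Bj], [F]). We include the short proofs.

\begin{lemma}\label{lem:exact}
If $L$ is Gorenstein* and $x<y$, then the complex $C([x,y])$ is exact.
\end{lemma}

\begin{proof}
Let $C'\subset C([x,y])$ be the subcomplex spanned by the faces other than $y$, and
let $S$ be the augmented chain complex of the order complex of $(x,y)$. For $x<z<y$
let $c_z\in S$ be the sum of all maximal totally ordered subsets of $(x,z]$, and let
$c_x$ be the empty simplex. By thinness $z\mapsto c_z$ is a chain map $C'\to S$.

Filter $C'$ by rank and $S$ by the rank of the greatest element of a simplex. The
part of the associated graded complex of $S$ which belongs to $z>x$ is the shifted
augmented chain complex of $(x,z)$. Its homology is spanned by $c_z$. So $C'\to S$
is a quasi-isomorphism. Hence the homology of $C'$ is one-dimensional and lies in
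the top degree, where it is spanned by the nonzero cycle $\partial y$.
\end{proof}

\begin{lemma}\label{lem:away}
Let $L$ be Gorenstein* and $x<\one$, $x\neq\zero$. Then the subcomplex of $C(L)$
spanned by the faces $y$ with $y\wedge x=\zero$ is exact.
\end{lemma}

\begin{proof}
For $u\leq x$ let $E_u$ be spanned by the faces $y$ with $y\wedge x=u$. Its
differential is $\partial$ followed by the omission of all other faces. Filter
$C([u,\one])$ by the rank of $y\wedge x$. The associated graded complex is
$\bigoplus_{u\leq u'\leq x}E_{u'}$, and $E_u$ is a subcomplex. The complex
$C([u,\one])$ is exact by Lemma \ref{lem:exact}. By descending induction on $u$
every $E_u$ is exact. Now take $u=\zero$.
\end{proof}

\section{Review of homological minors and the van Kampen--Flores obstruction}

\subsection{Homological minors}
The following definition adapts to lattices the homological minors of [W] and the
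homological almost-embeddings of [GPPTW]. Put $[t]=\{1,\dots,t\}$. For a function
$\gamma$ on subsets of $[t]$ we write
$\gamma(\partial\sigma)=\sum_{i\in\sigma}\gamma(\sigma\setminus\{i\})$.

\begin{defn}
Let $L$ be a thin lattice and $0\leq a\leq t$. An {\em $(a,t)$-minor} of $L$ assigns
to each $\sigma\subset[t]$ with $|\sigma|\leq a$ a chain
$\gamma(\sigma)\in C_{|\sigma|}(L)$ so that
\begin{itemize}
\item[(M1)] $\gamma(\emptyset)=\zero$;
\item[(M2)] $\partial\gamma(\sigma)=\gamma(\partial\sigma)$;
\item[(M3)] if $\sigma\cap\sigma'=\emptyset$, $x$ occurs in $\gamma(\sigma)$ and $x'$
occurs in $\gamma(\sigma')$, then $x\wedge x'=\zero$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:vKF}
A Gorenstein* lattice $L$ of rank $r$ has no $(a,3a)$-minor if $a<r\leq 2a$.
\end{prop}

The proof occupies the rest of the section. It is the classical argument with
deleted joins (see [M]), carried out on chains as in [GPPTW].

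\subsection{The deleted join}
Let $D\subset C(L)\otimes C(L)$ be the subcomplex spanned by the tensors $x\otimes y$
with $x,y\neq\one$ and $x\wedge y=\zero$. It is graded by $\rk x+\rk y$. The
involution $T(x\otimes y)=y\otimes x$ commutes with $\partial$. It is the identity on
$D_0$, and for $j\geq 1$ it permutes the basis of $D_j$ without fixed points. Hence
\begin{equation}\label{eq:free}
\Ker(1+T)=\im(1+T)\quad\text{on }D_j,\ j\geq 1.
\end{equation}

\begin{lemma}\label{lem:D}
We have $H_j(D)=0$ for $j\neq r-1$.
\end{lemma}

\begin{proof}
Filter $D$ by the rank of the first factor $x$. The summand of the associated graded
complex which belongs to a face $x\neq\zero$ is exact by Lemma \ref{lem:away}. The
summand for $x=\zero$ is $C(L)$ with $\one$ removed. By Lemma \ref{lem:exact} it has
homology only in degree $r-1$.
\end{proof}

\begin{lemma}\label{lem:BU}
There are no chains $h_j\in D_j$, $1\leq j\leq r$, such that
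\begin{equation}\label{eq:hemi}
\partial h_1=\zero\otimes\zero,\qquad \partial h_j=(1+T)h_{j-1}\quad\text{for }j\geq 2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose there are. The relations imply that each $(1+T)h_j$ is a cycle. For $j\geq r$
it is a boundary by Lemma \ref{lem:D}, so the sequence can be continued for all $j$.

Call $h_j$ trivial if it lies in $(1+T)D+\partial D$. For large $j$ we have $D_j=0$,
so $h_j$ is trivial. If $h_j=(1+T)u+\partial w$ with $j\geq 2$, then
$(1+T)(h_{j-1}+\partial u)=0$, and $h_{j-1}$ is trivial by \eqref{eq:free}. Therefore
$h_1=(1+T)u+\partial w$ for some $u,w$. Then $\zero\otimes\zero=(1+T)\partial u=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vKF}]
Split $[3a]$ into $a$ triples. Let $D'$ be the complex spanned by the tensors
$\sigma\otimes\sigma'$, where $\sigma,\sigma'\subset[3a]$ are disjoint and each of
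them meets every triple at most once. It is graded by $|\sigma|+|\sigma'|$ and
carries the involution $T$. For $a=1$ it is the augmented chain complex of a hexagon,
with homology only in degree $2$. In general it is the $a$-th tensor power of that
complex, so it has homology only in degree $2a$. Hence we can successively choose
$h_1,\dots,h_{2a}\in D'$ which satisfy \eqref{eq:hemi}, with
$\emptyset\otimes\emptyset$ in place of $\zero\otimes\zero$.

Let $\gamma$ be an $(a,3a)$-minor. Since $a<r$, the face $\one$ does not occur in it.
By (M1)--(M3), $\gamma\otimes\gamma$ is a chain map $D'\to D$ which commutes with $T$
and sends $\emptyset\otimes\emptyset$ to $\zero\otimes\zero$. As $r\leq 2a$, the
images of $h_1,\dots,h_r$ contradict Lemma \ref{lem:BU}.
\end{proof}

\section{Local bases relative to a random set of vertices}

In this section $\cF$ and $V$ are finite sets, and each $G\in\cF$ is given a subset
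$V(G)\subset V$ with at most $m$ elements. Let $\psi$ be a linear map defined on
$\bbF^{\cF}$ and put $R=\dim\im\psi$. One can express every $\psi(G)$ through $R$
members of $\cF$, but one has no control over their vertices. The next lemma gives
this control at the cost of a constant factor. The counting in part b) is in the
manner of Clarkson and Shor [CS].

\begin{lemma}\label{lem:basis}
One can assign to each $A\subset V$ a subset $B_A\subset\cF$ and a linear map
$b_A:\bbF^{\cF}\to\bbF^{B_A}$ so that the following hold.

a) For every $G\in\cF$ we have $G+b_A(G)\in\Ker\psi$, and each $H$ which occurs in
$b_A(G)$ satisfies $V(H)\subset A\cup V(G)$.

b) Let $0<p<1$. If $A$ contains each element of $V$ independently with probability
$p$, then $\bbE|B_A|\leq p^{-m}R$.
\end{lemma}

\begin{proof}
For $U\subset V$ put $\cF[U]=\{G\in\cF\mid V(G)\subset U\}$. For $\tau\subset U$
consider the quotient space
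$$Q_U(\tau)=\big\langle\psi(G)\mid G\in\cF[U]\big\rangle\big/
\big\langle\psi(G)\mid G\in\cF[U],\ \tau\not\subset V(G)\big\rangle .$$
For each $\tau\subset V\setminus A$, including the empty set, choose a subset
$B_A(\tau)\subset\cF[A\cup\tau]$ which maps bijectively onto a basis of
$Q_{A\cup\tau}(\tau)$. Let $B_A$ be the union of these subsets.

a) We claim that $\langle\psi(\cF[A\cup\tau])\rangle$ is spanned by the images of the
sets $B_A(\tau')$ with $\tau'\subset\tau$. Indeed, a member $G$ of $\cF[A\cup\tau]$
with $\tau\not\subset V(G)$ lies in $\cF[A\cup\tau']$ for the proper subset
$\tau'=V(G)\setminus A$ of $\tau$. So the claim follows by induction on $|\tau|$.
Given $G\in\cF$, apply the claim to $\tau=V(G)\setminus A$, and let $b_A(G)$ be a sum
of members of these sets with $\psi(b_A(G))=\psi(G)$.

b) Put $\theta=(1-p)/p$. For $\tau\subset U$ we have
$\bbP(A=U\setminus\tau)=\theta^{|\tau|}\,\bbP(A=U)$. Therefore
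$$\bbE|B_A|\leq\sum_{U\subset V}\bbP(A=U)\sum_{\tau\subset U}\theta^{|\tau|}\dim Q_U(\tau).$$
Fix $U$ and choose $S\subset\cF[U]$ with $|S|\leq R$ whose image spans
$\langle\psi(\cF[U])\rangle$. Then $\dim Q_U(\tau)$ is at most the number of $G\in S$
with $\tau\subset V(G)$. So the inner sum is at most
$$\sum_{G\in S}(1+\theta)^{|V(G)|}\leq p^{-m}R.\qedhere$$
\end{proof}

\section{Construction of minors from dense families of faces}

Fix positive integers $t$ and $m$. Define $\kappa_0=1$ and, for $1\leq a\leq t$,
$$\kappa_a=m\,q_a\,(q_a+1)^{2m}\,\kappa_{a-1},\qquad\text{where }q_a=\binom ta .$$
We need the next theorem only for $\psi=\partial$, but the induction requires a
general $\psi$.

\begin{thm}\label{thm:minor}
Let $L$ be a thin lattice and $0\leq a\leq t$. Let $\cF\subset L_a$ be a set of faces
with at most $m$ flags each. Let $\psi$ be a linear map on
$\bbF^{\cF}\subset C_a(L)$ whose kernel consists of cycles. Assume that
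$$|\cF|>\kappa_a\dim\im\psi .$$
Then $L$ has an $(a,t)$-minor $\gamma$ such that
\begin{itemize}
\item[(i)] every face which occurs in some $\gamma(\sigma)$ lies in a member of $\cF$;
\item[(ii)] $\gamma(\partial\pi)\in\Ker\psi$ for every $\pi\subset[t]$ with
$|\pi|=a+1$.
\end{itemize}
\end{thm}

Note that (i) gives $\gamma(\sigma)\in\bbF^{\cF}$ for $|\sigma|=a$, so (ii) makes
sense.

\begin{proof}
We use induction on $a$. If $a=0$, the assumption forces $\cF=\{\zero\}$ and
$\psi=0$, and we put $\gamma(\emptyset)=\zero$. Let $a\geq 1$, and write $q=q_a$,
$p=1/(q+1)$ and $R=\dim\im\psi$.

\medskip

Step 1: Choice of a colouring and of a vertex. We use $q+1$ colours: white, and one
colour for each $\sigma\subset[t]$ with $|\sigma|=a$. Colour the vertices of $L$
independently and uniformly at random. Let $A_\sigma$ be the set of vertices of
colour $\sigma$. Denote by $B_\sigma$ and $b_\sigma$ the set and the map which Lemma
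\ref{lem:basis} assigns to $A_\sigma$. Let $\cF_0$ consist of the members of $\cF$
all of whose vertices are white. Then
$$\bbE|\cF_0|\geq p^m|\cF|>\kappa_{a-1}\,m\,q\,p^{-m}R
\geq\kappa_{a-1}\,m\ \bbE\sum_\sigma|B_\sigma|.$$
Fix a colouring with $|\cF_0|>\kappa_{a-1}\,m\sum_\sigma|B_\sigma|$.

For a vertex $v$ and $X\subset\cF$ put $X^v=\{G\in X\mid G\geq v\}$. Every member of
$\cF$ has at least one and at most $m$ vertices. Summing over $v$ we find a vertex
with
\begin{equation}\label{eq:dense}
|\cF_0^v|>\kappa_{a-1}\sum_\sigma|B_\sigma^v| .
\end{equation}

\medskip

Step 2: Passage to the link. The lattice $L'=[v,\one]$ is thin. The set
$\cF'=\cF_0^v$ consists of faces of rank $a-1$ in $L'$, with at most $m$ flags each.
Let $\partial'$ be the differential of $C(L')$. For $x\geq v$ write
$$\partial x=\partial'x+\iota x,$$
where $\iota x$ is the sum of the faces covered by $x$ which do not contain $v$. The
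terms of the identity $\partial^2x=0$ which do not contain $v$ give
\begin{equation}\label{eq:iota}
\partial\iota=\iota\partial'.
\end{equation}
Also $\iota v=\zero$.

Define $\psi':\bbF^{\cF'}\to\bigoplus_\sigma\bbF^{B_\sigma^v}$ by letting the
$\sigma$-component of $\psi'(c)$ be the sum of those terms of $b_\sigma(c)$ which
contain $v$. Suppose that $\psi'(c)=0$ and take any $\sigma$. The chain
$c+b_\sigma(c)$ lies in $\Ker\psi$, so $\partial c=\partial b_\sigma(c)$. No face on
the right contains $v$, hence $\partial'c=0$. Thus $\Ker\psi'$ consists of cycles of
$L'$. By \eqref{eq:dense} the induction hypothesis applies to $L'$, $\cF'$, $\psi'$.
It gives an $(a-1,t)$-minor $\gamma'$ of $L'$ with the properties (i) and (ii).

\medskip

Step 3: Definition of $\gamma$. For $|\sigma|=a$ put
$c_\sigma=\gamma'(\partial\sigma)$. This chain lies in $\Ker\psi'$ by (ii). Define
$$\gamma(\sigma)=\begin{cases}
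\iota\gamma'(\sigma)&\text{if }|\sigma|<a,\\
b_\sigma(c_\sigma)&\text{if }|\sigma|=a.
\end{cases}$$
Ranks in $L$ exceed ranks in $L'$ by one, so $\gamma(\sigma)\in C_{|\sigma|}(L)$. No
face which occurs in $\gamma(\sigma)$ contains $v$. Property (i) is clear, and (M1)
holds because $\gamma'(\emptyset)=v$.

For $|\sigma|<a$ the relation (M2) follows from \eqref{eq:iota}. For $|\sigma|=a$ we
have $c_\sigma+\gamma(\sigma)\in\Ker\psi$ and $\partial'c_\sigma=0$, so that
$$\partial\gamma(\sigma)=\partial c_\sigma=\iota c_\sigma=\gamma(\partial\sigma).$$

Let $|\pi|=a+1$. The sum of the chains $c_\sigma$ over the $a$-subsets
$\sigma\subset\pi$ is zero, since every $(a-1)$-subset of $\pi$ contributes twice.
Hence $\gamma(\partial\pi)=\sum_\sigma(c_\sigma+\gamma(\sigma))\in\Ker\psi$. This is
(ii).

It remains to check (M3). For $|\sigma|\leq a$ let $U(\sigma)$ be the union of the
sets $V(x)\setminus\{v\}$, where $x$ occurs in $\gamma'(\tau)$ for some
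$\tau\subset\sigma$ with $|\tau|<a$. All these vertices are white, by (i) for
$\gamma'$. The vertices of a face which occurs in $\gamma(\sigma)$ lie in $U(\sigma)$
if $|\sigma|<a$. They lie in $U(\sigma)\cup A_\sigma$ if $|\sigma|=a$, by Lemma
\ref{lem:basis} a).

Now let $\sigma\cap\sigma'=\emptyset$. Two faces $x$, $x'$ which contribute to
$U(\sigma)$ and $U(\sigma')$ respectively satisfy $x\wedge x'=v$, by (M3) for
$\gamma'$. So $V(x)\cap V(x')=\{v\}$, and $U(\sigma)\cap U(\sigma')=\emptyset$. The
sets $A_\sigma$ are pairwise disjoint and contain no white vertex. This proves (M3)
and the theorem.
\end{proof}

\section{Some immediate consequences}

\subsection{}
We can now prove Theorem \ref{thm:shadow}. Take $t=3a$ and let $\psi$ be the
restriction of $\partial$ to $\bbF^{\cF}$. Then $\dim\im\psi\leq|\cF^-|$. By
Proposition \ref{prop:vKF} the lattice $L$ has no $(a,3a)$-minor, so Theorem
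\ref{thm:minor} gives $|\cF|\leq\kappa_a|\cF^-|$. Since $q_j+1\leq 8^a$ for all $j$,
$$\kappa_a\leq\big(m\cdot 8^{a(2m+1)}\big)^a\leq 2^{10a^2m}.$$
This completes the proof.

\subsection{}
We shall use the theorem in its dual form.

\begin{cor}\label{cor:up}
Let $I$ be a Gorenstein* lattice of rank $a+b$, where $1\leq a\leq b$. Then the
number of faces $y\in I_a$ with $\Phi(y,\one)\leq m$ is at most
$2^{10b^2m}\,|I_{a+1}|$.
\end{cor}

\begin{proof}
In the dual lattice these faces have rank $b$ and at most $m$ flags. Moreover
$(a+b)/2\leq b<a+b$, so Theorem \ref{thm:shadow} applies.
\end{proof}

\begin{remark}
The case $a=b$ is essential below. It is the case of $(a-1)$-dimensional cells in a
sphere of dimension $2(a-1)$, and it lets us pass from the middle rank of an
interval to the next one.
\end{remark}

\section{Proof of the flag number and bounded face theorems}

Let $L$ be a Gorenstein* lattice of rank $r$. Let $\alpha=(a_1,\dots,a_s)$ be a
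sequence of positive integers with sum $r$, and let $K$ be a positive integer. We say
that $\alpha$ is {\em $K$-abundant} if $\Phi(L)\leq Kf_\alpha(L)$.

A partial flag $y=(y_0<\dots<y_s)$ of type $\alpha$ is contained in exactly
$$w(y)=\prod_{i=1}^s\Phi(y_{i-1},y_i)$$
flags, and $\sum_yw(y)=\Phi(L)$. So for a $K$-abundant $\alpha$ we have
\begin{equation}\label{eq:half}
\#\{y\text{ of type }\alpha\mid w(y)\leq 2K\}\ \geq\ \tfrac12f_\alpha(L)\ \geq\
\frac{\Phi(L)}{2K}.
\end{equation}

\begin{lemma}\label{lem:move}
Assume that $\alpha$ is $K$-abundant and that $a_i\leq a_{i+1}$. Let $\alpha'$ be
obtained from $\alpha$ by replacing $(a_i,a_{i+1})$ with $(a_i+1,a_{i+1}-1)$ and
omitting a zero term if one appears. Then $\alpha'$ is $K'$-abundant, where
$K'=2K\cdot 2^{20r^2K}$.
\end{lemma}

\begin{proof}
Divide the partial flags counted in \eqref{eq:half} into classes according to their
members other than $y_i$. Fix a class and put $I=[y_{i-1},y_{i+1}]$. The faces $y_i$
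which appear in this class have rank $a_i$ in $I$ and satisfy
$\Phi(y_i,y_{i+1})\leq 2K$. By Corollary \ref{cor:up} there are at most
$2^{20r^2K}|I_{a_i+1}|$ of them.

A class together with an element of $I_{a_i+1}$ determines a partial flag of type
$\alpha'$, and different pairs give different partial flags. (If $a_{i+1}=1$, the
element is $y_{i+1}$.) Summing over the classes we get
$\Phi(L)/2K\leq 2^{20r^2K}f_{\alpha'}(L)$.
\end{proof}

\begin{lemma}\label{lem:sort}
If $\alpha$ is $K$-abundant, then some strictly decreasing sequence $\lambda$ with no
more terms than $\alpha$ is $K^*$-abundant, where $K^*$ depends only on $K$ and $r$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:move} as long as the sequence is not strictly decreasing. No step
increases the number of terms. Each step lowers the nonnegative integer
$\sum_{i=1}^s(r-a_1-\dots-a_i)$, so there are at most $\binom r2$ steps.
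\end{proof}

The sequence $(1,\dots,1)$ is $1$-abundant. So Lemma \ref{lem:sort} proves the (FN)
theorem.

We turn to the (BF) theorem. Assume first that $L$ has rank exactly $r=d(k)+1$. We
claim that some sequence $\lambda$ with first term $\lambda_1\geq k+1$ is
$K$-abundant, where $K$ depends only on $k$. Start with the sequence $\lambda$ given
by the (FN) theorem. If $\lambda_1\leq k$, then $r\leq k(k+1)/2$, with equality only
for $\lambda=(k,k-1,\dots,1)$.

{\it Case 1:} $k=2$. Here $r=4>k(k+1)/2$, so $\lambda_1\geq 3$.

{\it Case 2:} $k\geq 3$. Here $r=k(k+1)/2$, and we only have to deal with
$\lambda=(k,\dots,4,3,2,1)$. Let $\alpha=(k,\dots,4,3,3)$, which means $(3,3)$ if
$k=3$. By Proposition \ref{prop:six} below, every interval $I=[y,\one]$ of rank $6$
satisfies
$$f_{(3,2,1)}(I)\leq\Phi(I)\leq 1872\,f_{(3,3)}(I).$$
Hence $f_\lambda(L)\leq 1872\,f_\alpha(L)$, and $\alpha$ is abundant with a constant
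which depends only on $k$. By Lemma \ref{lem:sort} the same is true of a strictly
decreasing sequence with at most $k-1$ terms. This sequence differs from
$(k,\dots,1)$, so its first term is at least $k+1$. The claim is proved.

Put $M=2K$. By \eqref{eq:half} there are at least $\Phi(L)/M$ partial flags $y$ of
type $\lambda$ with $\Phi(y_1)\leq M$. Extend each of them to a flag. The resulting
flags are distinct. In each of them the face of rank $k+1$ lies in $y_1$, so it has at
most $M$ flags. This proves the (BF) theorem in rank $r$.

If $L$ has larger rank, divide its flags into classes according to their members of
rank at least $r$. Each class is the set of flags of an interval $[\zero,x]$ of rank
$r$, to which the previous case applies. This completes the proof.

\begin{remark}\label{rem:sharp}
a) The (BF) theorem fails in dimension $2k-2$, even for polytopes. The cyclic polytope
of this dimension with $n$ vertices is $(k-1)$-neighbourly, so every $k$-face of its
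dual has $n-k+2$ facets.

b) It fails in all dimensions for regular CW spheres which are not strongly regular.
Start with an $n$-gon and repeatedly attach two cells along the whole of the previous
sphere. Every cell of dimension at least $2$ then has $n$ vertices.
\end{remark}

\section{Flags in dimension five}

\begin{prop}\label{prop:six}
Every Gorenstein* lattice $L$ of rank $6$ satisfies $\Phi(L)\leq 1872\,|L_3|$.
\end{prop}

\subsection{Intervals of rank three and four}
By thinness and Lemma \ref{lem:exact}, a Gorenstein* lattice of rank $3$ is the face
lattice of a $p$-gon. It has $2p$ flags, and $p\geq 3$ because it is a lattice.

Let $J$ be a Gorenstein* lattice of rank $4$. For a flag $(x_0<\dots<x_4)$ of $J$ let
$[x_0,x_3]$ be a $p$-gon and $[x_1,x_4]$ a $p'$-gon. The faces $x_1$, $x_2$, $x_3$ lie
in $2p'$, $4$, $2p$ flags respectively. Lemma \ref{lem:exact} gives
$|J_1|-|J_2|+|J_3|=2$, that is,
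\begin{equation}\label{eq:euler}
\sum_{\text{flags of }J}\Big(\frac1p+\frac1{p'}-\frac12\Big)=4>0.
\end{equation}

The following fact is well known for simple polytopes (see, e.g., [DFGLZ]).

\begin{lemma}\label{lem:tetra}
Suppose that an edge $uv$ of $J$ lies in two triangles, and that $u$ and $v$ each lie
on exactly three edges. Then $J$ has $24$ flags.
\end{lemma}

\begin{proof}
Let the triangles be $uvw$ and $uvw'$. Each is the join of its vertices, so
$w\neq w'$. The edges at $u$ are $uv$, $uw$, $uw'$. Hence there is a $2$-face $P_u$
which contains $uw$ and $uw'$ but not $uv$, and therefore not $v$. Define $P_v$
similarly. Then $P_u\neq P_v$, so $P_u\wedge P_v$ is an edge $ww'$. By Lemma
\ref{lem:exact} the nonzero cycle $uw+uw'+ww'$ equals $\partial P_u$. So $P_u$ is a
triangle, and likewise $P_v$. The sum of our four triangles is a nonzero cycle, hence
equals $\partial\one$. Each of them has $6$ flags.
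\end{proof}

\subsection{Proof of Proposition \ref{prop:six}}
Write $n_j=|L_j|$ and $\Phi=\Phi(L)$. Every vertex lies on at least three edges, so
$3n_1\leq 2n_2$, and dually $3n_5\leq 2n_4$. By Lemma \ref{lem:exact} we have
$n_1-n_2+n_3-n_4+n_5=2$. It follows that
\begin{equation}\label{eq:n}
n_2+n_4\leq 3n_3 .
\end{equation}

Choose a flag $(x_0<\dots<x_6)$ uniformly at random. For $1\leq i\leq 4$ let
$[x_{i-1},x_{i+2}]$ be a $p_i$-gon. Put
$$X=1/p_1,\quad Y=1/p_4,\quad \delta_i=\bbP(p_i>3),\quad\delta=\delta_2+\delta_3.$$
The face $x_3$ lies in $4p_1p_4$ flags, so
$$\eta:=\bbE(XY)=4n_3/\Phi .$$
We have to show that $\eta\geq 1/468$.

Apply \eqref{eq:euler} to the intervals $[x_0,x_4]$ and $[x_2,x_6]$. Since
$\bbE(1/p_i)\leq\frac13-\frac{\delta_i}{12}$, we get
\begin{equation}\label{eq:lower}
\bbE(X+Y)\geq\frac13+\frac{\delta}{12}.
\end{equation}
From $(\frac13-X)(\frac13-Y)\geq 0$ we obtain $X+Y\leq\frac13+3XY$. Together with
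\eqref{eq:lower} this gives
\begin{equation}\label{eq:delta}
\delta\leq 36\eta .
\end{equation}
If $p_1,p_4\geq 4$, then in the same way $X+Y\leq\frac14+4XY$. Therefore
\begin{equation}\label{eq:upper}
\bbE(X+Y)\leq\frac14+\frac{\bbP(p_1=3)+\bbP(p_4=3)}{12}+4\eta .
\end{equation}

It remains to bound the frequency of triangles. Let $Z$ be the event that both faces
strictly between $x_2$ and $x_4$ are triangles. The probability that some vertex of
$x_2$ lies on more than three edges of $x_4$ is at most $2\delta_2$. If this does not
happen and $Z$ holds, then by Lemma \ref{lem:tetra} the face $x_4$ lies in exactly $48$
flags of $L$. So $\bbP(Z)\leq 2\delta_2+48n_4/\Phi$.

Now fix all members of the flag except $x_3$ and $x_4$, and suppose that $p_3=3$. There
are $6$ flags with these members. If $j$ of the three possible faces $x_3$ are
triangles, then $2j$ of these flags have $p_1=3$ and $j(j-1)$ of them lie in $Z$. Since
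$2j\leq 2+j(j-1)$, we conclude that
$$\bbP(p_1=3)\leq\frac13+\delta_3+\bbP(Z)\leq\frac13+\delta_3+2\delta_2+\frac{48n_4}{\Phi}.$$
Adding the dual inequality and using \eqref{eq:n}, we find
$$\bbP(p_1=3)+\bbP(p_4=3)\leq\frac23+3\delta+36\eta .$$
Substitute this in \eqref{eq:upper} and compare with \eqref{eq:lower}. The result is
$\frac13\leq 2\delta+84\eta$. By \eqref{eq:delta} the right hand side is at most
$156\eta$. So $\eta\geq 1/468$, which proves the proposition.

\end{document}
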